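\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Complete convergence for non-attractive spin systems]{Complete convergence for non-attractive spin systems of large range and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finite-state spin systems on $\Z^d$ with an interaction of large but fixed range. Suppose that the mean-field equation has a linearly stable interior equilibrium whose droplets invade their surroundings. We prove that, on the event that such droplets keep appearing, the spin system converges in law to one stationary distribution, whatever the initial state. No attractiveness, duality, reversibility or smallness of the interaction is assumed. As applications, we obtain (i) exponential ergodicity for positive rates, even if the mean-field equation has other stable states; (ii) the complete convergence theorem for the epidemic with recovery (SIRS model) of large range, in every dimension and for all supercritical parameters.

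\medskip
\noindent\textbf{Keywords:} Interacting particle system, Kac interaction, complete convergence, block construction, SIRS model.

\smallskip
\noindent\textbf{MSC 2020:} 60K35, 82C22, 92D30.
\end{abstract}

\maketitle

\section{Introduction, main result and applications}

\subsection{Introduction}
Let $S$ be a finite set, and let $\Delta\subset\R^S$ be the simplex of probability row vectors, with vertices $e_a$. Let $J$ be a probability density on $\R^d$, $d\ge1$. For an integer $R$, the \emph{range}, set
\[
J^R_0=0,\qquad J^R_n=\frac{J(n/R)}{\sum_{m\neq0}J(m/R)}\quad(n\neq0),\qquad h_i(x)=\sum_{j}J^R_{i-j}\,e_{x_j}\quad(x\in S^{\Z^d}).
\]
We study the Markov process $(X_t)_{t\ge0}$ with generator
\begin{equation}\label{gen}
Lf(x)=\sum_{i\in\Z^d}\sum_{b\in S}c_{x_ib}\big(h_i(x)\big)D_{ib}f(x),\qquad D_{ib}f(x)=f(x^{i,b})-f(x).
\end{equation}
Here $x^{i,b}$ is $x$ with the state at $i$ replaced by $b$, and $c_{ab}:\Delta\to[0,\infty)$, $c_{aa}=0$. Let $Q(h)$ be the matrix with off-diagonal entries $c_{ab}(h)$ and zero row sums. On bounded time intervals, the limit $R\to\infty$ is the mean-field equation
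\begin{equation}\label{mf}
\partial_tp_t(r)=p_t(r)\,Q\big(J*p_t(r)\big),\qquad r\in\R^d,\quad p_t(r)\in\Delta;
\end{equation}
see \cite{DOPT,D95}. Our aim is to deduce from \eqref{mf} the limit of the law of $X_t$ as $t\to\infty$, at fixed $R$ and in infinite volume. This question arises in three ways.

\subsubsection{Stationary distributions obtained by block constructions}
Durrett and Levin \cite{DL} proposed to read off the behaviour of a spatial model from its mean-field limit. The block construction \cite{D95,DN94} justifies part of this principle. If a state of the limiting equation spreads, a comparison with oriented percolation produces a stationary distribution close to it. The comparison gives neither uniqueness nor convergence. For these one has relied on further structure, such as attractiveness in \cite{BG,BPSV} or an annihilating dual in \cite{CP}. Most multitype models have neither.

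\subsubsection{The epidemic with recovery}
A basic example is the SIRS, or forest fire, model, in which sites pass cyclically through the states susceptible, infected and immune. Durrett and Neuhauser \cite{DN91} proved the existence of a non-trivial stationary distribution for the planar nearest-neighbour model; see also \cite{BGS}. Immunity destroys attractiveness, since an early infection can block a later one. To our knowledge, uniqueness of the non-trivial stationary distribution and complete convergence have remained open, also for large range.

\subsubsection{Ergodicity beyond weak interaction}
The Dobrushin-type criterion \cite[Theorem I.4.1]{Lig} adds up the absolute values of all influences, and its threshold does not improve as $R$ grows. Crawford and De Roeck \cite{CR} treat small perturbations of attractive systems. For diffusions on graphs, the uniform-in-time estimates of \cite{LP} also need a small interaction. For diffusions on the complete graph, Delarue and Tse \cite{DT} replaced smallness by stability of the linearised equation. On $\Z^d$ there is a further difficulty: at fixed $R$, arbitrarily large regions far from equilibrium can be present at all times.

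\subsection{Main result}
Throughout, $|\cdot|$ is the maximum norm. Let $\mathscr P$ be the set of measurable \emph{profiles} $p:\R^d\to\Delta$ with the weak-$*$ topology of $L^\infty$. It is compact, and it is metrised by
\[
\dist(p,q)=\sum_{l\ge1}2^{-l}\Big|\frac1{\operatorname{vol}\Lambda_l}\int_{\Lambda_l}(p-q)\Big|,
\]
where $(\Lambda_l)$ lists the dyadic cubes. We write $\theta_rp=p(r+\cdot)$, and $\Phi_t$ for the flow of \eqref{mf}, which is well posed in $L^\infty$. The profile of a configuration $x$ is $\hat x(r)=e_{x_{\lfloor Rr\rfloor}}$. We assume the following.

\begin{enumerate}
\item[$({\bf A}_1)$] $J$ is bounded, almost everywhere continuous, and zero outside $[-1,1]^d$. The rates $c_{ab}$ are of class $C^2$ on $\Delta$.
\item[$({\bf A}_2)$] There is $p_*\in\Delta$ with positive entries and $p_*Q(p_*)=0$. The constant profile $p_*$ has a neighbourhood $\mathscr N_0$ in $\mathscr P$ such that
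\[
\lim_{t\to\infty}\sup_{p\in\mathscr N_0}\dist(\Phi_tp,p_*)=0.
\]
\end{enumerate}
Put $Q_*=Q(p_*)$. For $q\in\R^S$, define a matrix $B(q)$, linear in $q$ and with zero row sums, by
\[
B(q)_{ab}=\frac{\d}{\d s}\Big|_{s=0}\big(q\,Q(p_*+s(e_a-p_*))\big)_b,\qquad\text{and let } B_*=B(p_*).
\]
Let $\Sigma\subset\mathbb C$ be the closure of the range of the Fourier transform of $J$. It is compact and contains $0$.
\begin{enumerate}
\item[$({\bf A}_3)$] For every $\zeta\in\Sigma$, the map $\mu\mapsto\mu(Q_*+\zeta B_*)$ on complex row vectors of sum zero has only eigenvalues with negative real part.
\end{enumerate}

\begin{remark}
$({\bf A}_3)$ is linear stability at every wave number. A weak-$*$ neighbourhood leaves the profile unrestricted outside a bounded set. So $({\bf A}_2)$ says that a large droplet of $p_*$ takes over, whatever surrounds it. This is a version of the spreading condition used for existence in \cite{D95,DN94}. It allows other stable equilibria and periodic orbits of \eqref{mf}.
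\end{remark}

For an open set $\mathscr V\subset\mathscr P$, define the event
\[
\mathcal S=\big\{\text{for arbitrarily large }t\text{ there is }z\in\Z^d\text{ with }\theta_z\hat X_t\in\mathscr V\big\}.
\]

\begin{theorem}\label{main}
Assume $({\bf A}_1)$--$({\bf A}_3)$. There are an open neighbourhood $\mathscr V$ of $p_*$ and constants $c,R_0>0$ such that, for every $R\ge R_0$, the process has a translation invariant stationary distribution $\pi_R$ with the following properties.
\begin{enumerate}
\item[(i)] For every initial state $x$, every event $A\subset\mathcal S$ and every continuous $\varphi$,
\[
\lim_{t\to\infty}\E_x\big[\varphi(X_t)\1_A\big]=\pi_R(\varphi)\,\P_x(A).
\]
\item[(ii)] If $\hat x\in\mathscr V$, then $\P_x(\mathcal S)\ge1-\e^{-cR^d}$.
\item[(iii)] As $R\to\infty$, $\pi_R$ converges weakly to the product measure with marginals $p_*$.
\end{enumerate}
\end{theorem}

\begin{remark}
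{\it Signs.} The main new step is Proposition \ref{onestep}. Near equilibrium, the effect of changing one spin is described by a linear equation that retains the signs of the influences. Hence $({\bf A}_3)$ gives contraction, however large their absolute values are. The proof pairs a backward equation with its forward adjoint, as in Bismut \cite{Bis}, and controls second differences by a martingale energy estimate.

{\it Rare regions.} Contraction outside rare bad regions is used for Gibbs measures in \cite{BKMP}. Paths of influence are combined with contours for low-noise Toom models in \cite{MP}. Section \ref{secbar} follows these ideas, and uses the contour method for oriented percolation \cite{D84}.
\end{remark}

\subsection{Applications}

\subsubsection{Exponential ergodicity}
With positive rates, a droplet forms sooner or later. The other stable states of \eqref{mf} then produce no further stationary distribution.

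\begin{theorem}\label{erg}
Assume $({\bf A}_1)$--$({\bf A}_3)$, and that $c_{ab}>0$ on $\Delta$ for $a\ne b$. For all large $R$ there is $c_R>0$ such that, for every local function $\varphi$,
\[
\sup_x\big|\E_x\varphi(X_t)-\pi_R(\varphi)\big|\le C_{\varphi,R}\,\e^{-c_Rt},\qquad t\ge0.
\]
In particular, $\pi_R$ is the only stationary distribution.
\end{theorem}

\subsubsection{Complete convergence for the epidemic with recovery}
Let $S=\{0,1,2\}$, standing for susceptible, infected and immune. The non-zero rates are
\begin{equation}\label{sirs}
c_{01}(h)=\beta h(1),\qquad c_{12}(h)=1,\qquad c_{20}(h)=\alpha.
\end{equation}
Let $q(x)$ be the probability, starting from $x$, that there are infected sites at all times. Let $\delta_{\bf0}$ be the point mass at the all-susceptible configuration.

\begin{theorem}\label{cc}
Let $\beta>1$ and $\alpha>0$. Let $J$ be as in $({\bf A}_1)$, even, and bounded away from zero near the origin. For all large $R$, the model \eqref{sirs} has a stationary distribution $\pi_R\ne\delta_{\bf0}$ such that, for every initial state $x$,
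\[
\operatorname{Law}(X_t)\Longrightarrow q(x)\,\pi_R+(1-q(x))\,\delta_{\bf0},\qquad t\to\infty.
\]
Moreover, $q(x)>0$ whenever $x$ has an infected site. The stationary distributions are exactly the convex combinations of $\pi_R$ and $\delta_{\bf0}$.
\end{theorem}

\begin{remark}
The choice $J=2^{-d}\1_{[-1,1]^d}$ gives the usual box neighbourhoods. The condition $\beta>1$ is sharp: for $\beta\le1$ a finite infection dies out, by comparison with a branching process. The lower bound on $R$ depends on $\alpha,\beta,J$, and the nearest-neighbour model is not covered.
\end{remark}

Theorem \ref{main} is proved in Section \ref{sec2}. Theorems \ref{erg} and \ref{cc} are proved in Section \ref{sec3}, the latter by means of a Lyapunov functional valid for all $\alpha>0$ and $\beta>1$.

\section{Proof of Theorem \ref{main}}\label{sec2}

Write $\nabla_i\varphi(x)=\max_{a,b}|\varphi(x^{i,a})-\varphi(x^{i,b})|$. Let $\mathscr D$ be the algebra of continuous functions with $\sum_i\|\nabla_i\varphi\|_\infty<\infty$. By \cite[Theorem I.3.9]{Lig}, \eqref{gen} generates a Feller semigroup $P_t$. This semigroup preserves $\mathscr D$, with bounds locally uniform in $t$, and its generator equals $L$ on $\mathscr D$.

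We use the following graphical construction. Each site $i$ and pair $a\ne b$ carries a Poisson clock of rate $\bar c=\max_{a,b}\|c_{ab}\|_\infty$, with uniform marks in $[0,\bar c]$. At a ring, the site moves to $b$ if it is in state $a$ and the mark is below $c_{ab}(h_i)$.

Let $\mathcal J_R$ be the integral operator with kernel $R^dJ^R_{\lfloor Rr\rfloor-\lfloor Rr'\rfloor}$, so that $\mathcal J_R\hat x(r)=h_{\lfloor Rr\rfloor}(x)$. By $({\bf A}_1)$, we have $J^R_n\le CR^{-d}$ and
\begin{equation}\label{JR}
|\mathcal J_Rf-J*f|\le g_R*|f|,\qquad \operatorname{supp}g_R\subset[-2,2]^d,\quad\|g_R\|_{L^1}\to0.
\end{equation}

\subsection{The mean-field approximation}
The law of large numbers is classical. We need a version that holds jointly at many places and tolerates small modifications.

\begin{lemma}\label{lln}
The map $(t,p)\mapsto\Phi_tp$ is continuous. Moreover, given $T,\delta,C_0>0$ and $\ell\in\mathbb N$, there is $c>0$ such that the following holds for large $R$. Let $X_0=x$, and let $Y$ be a random configuration that differs from $X_T$ at $N$ sites, where $\E\e^{N/C_0}\le2$. Let $\mathcal E$ be the set of $r\in\ell^{-1}\Z^d$ for which
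\[
\sup_{t\le T}\dist(\theta_r\hat X_t,\theta_r\Phi_t\hat x)>\delta\quad\text{or}\quad\dist(\theta_r\hat Y,\theta_r\Phi_T\hat x)>\delta.
\]
Then $\P(E\subset\mathcal E)\le\e^{-cR^d|E|}$ for every finite set $E$.
\end{lemma}

\begin{proof}
Consider measurable paths $p^n:[0,T]\to\mathscr P$ with $p^n_0\to p_0$. Suppose that the integral of
\[
p^n_t-p^n_0-\int_0^tp^n_sQ(J*p^n_s)\,\d s
\]
over each dyadic cube tends to zero, uniformly in $t$. The paths are asymptotically equicontinuous, so every subsequence has a further subsequence with a uniform limit $(p_t)$. Along it, $J*p^n_s\to J*p_s$ pointwise, and hence $p^n_sQ(J*p^n_s)\to p_sQ(J*p_s)$ weakly-$*$. Thus $p_t=\Phi_tp_0$. In particular, the flow is continuous.

By \eqref{JR},
\[
\hat X_t=\hat x+\int_0^t\hat X_sQ(J*\hat X_s)\,\d s+\hat M_t+o(1)
\]
uniformly as $R\to\infty$. Here $\hat M_t(r)$ is the compensated jump martingale of the site $\lfloor Rr\rfloor$. By the first paragraph and compactness of $\mathscr P$, there are finitely many cubes $\Lambda$ and some $\delta'>0$ with the following property for large $R$. If
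\begin{equation}\label{dev}
\sup_{t\le T}\dist(\theta_r\hat X_t,\theta_r\Phi_t\hat x)>\delta/2,
\end{equation}
then a component of one of the martingales $\pm\int_{r+\Lambda}\hat M_t$ exceeds $\delta'$ by time $T$.

Suppose that \eqref{dev} holds on a finite set $E'$. Select $m\ge|E'|/C$ points of $E'$ whose martingales involve disjoint sets of sites. Choose one martingale for each point, which can be done in at most $C^m$ ways, and stop it when it exceeds $\delta'$. The sum of the stopped martingales has jumps at most $CR^{-d}$ and predictable quadratic variation at most $CmR^{-d}$. By Bernstein's inequality for martingales, it exceeds $\delta'm$ with probability at most $\e^{-cmR^d}$. So \eqref{dev} holds on all of $E'$ with probability at most $\e^{-cR^d|E'|}$, for a smaller $c$.

If $r\in\mathcal E$ and \eqref{dev} fails, then $Y$ and $X_T$ differ at no fewer than $cR^d$ sites within distance $CR$ of $Rr$. If this happens for half of the points of $E$, then $N\ge cR^d|E|$, which has probability at most $2\e^{-cR^d|E|/C_0}$. Otherwise $E\subset\mathcal E$ forces \eqref{dev} on a subset of at least $|E|/2$ points. Summing over the at most $2^{|E|}$ subsets finishes the proof.
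\end{proof}

\begin{lemma}\label{lin}
There are $\eta\in(0,1/4)$ and $\lambda,C>0$ with the following properties. First, $|\mu\e^{tQ_*}|\le C\e^{-\lambda t}|\mu|$ for $\mu$ of sum zero. Second, for $|r_0|\le1$ the solution of
\begin{equation}\label{sigbar}
\partial_t\bar\sigma=\bar\sigma Q_*+(J*\bar\sigma)B_*,\qquad\bar\sigma_0=J(\cdot-r_0)(e_a-e_b),
\end{equation}
satisfies $\|\bar\sigma_t\|_\eta:=\int\e^{2\eta|r|}|\bar\sigma_t(r)|\,\d r\le C\e^{-\lambda t}$.
\end{lemma}

\begin{proof}
By $({\bf A}_3)$ and compactness of $\Sigma$, the norm of $\e^{t(Q_*+\zeta B_*)}$ on vectors of sum zero is at most $C\e^{-2\lambda t}$, uniformly in $\zeta\in\Sigma$. Taking $\zeta=0$ gives the first claim. Plancherel's theorem gives $\|\bar\sigma_t\|_{L^2}\le C\e^{-2\lambda t}$, and Gronwall's inequality gives $\int\e^{|r|}|\bar\sigma_t|\le C\e^{C't}$. Split the integral at $|r|=s:=2(C'+\lambda)t$. Then
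\[
\|\bar\sigma_t\|_\eta\le Cs^{d/2}\e^{2\eta s-2\lambda t}+C\e^{-s/2+C't},
\]
which is at most $C\e^{-\lambda t}$ if $\eta$ is small.
\end{proof}

\subsection{A gradient estimate over one time step}
Fix $\tau>0$. Constants $C_\tau$ may depend on $\tau$, and constants $C$ may not. Neither depends on $R$, $x$ or $\varphi$. We write $\|\cdot\|_2$ for the norm of $L^2(\P)$.

Run two configurations with the same clocks, and let $\mathcal I$ be the set of sites at which they have differed so far. A site $l$ joins $\mathcal I$ at rate at most $C\sum_{i\in\mathcal I}J^R_{l-i}$. Hence $|\mathcal I|$ is dominated by a Yule process. We can therefore fix $C_0=C_0(\tau)$ such that $\E\e^{2|\mathcal I|/C_0}\le2$ up to time $\tau$, whenever there are at most two initial differences.

If the only initial difference is at $k$, set $\Xi=\sum_{i\in\mathcal I}\e^{2|i-k|/R}$. It has jumps at most $\e^2\Xi$ and drift at most $C\Xi$. So the drift of $\Xi^2$ is at most $C\Xi^2$, and up to time $\tau$,
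\begin{equation}\label{Xi}
\E\,\Xi^2\le C_\tau.
\end{equation}

Given $X_0=x$, call $Y$ \emph{admissible} if it is as in Lemma \ref{lln}, with $T=\tau$ and this $C_0$. For $\varphi\in\mathscr D$ and $z\in\Z^d$, put
\[
G_\varphi(z,y)=\max_{i:\lfloor i/R\rfloor=z}\nabla_i\varphi(y),\qquad
\bar G_\varphi(z,x)=\sup_{Y\text{ admissible}}\|G_\varphi(z,Y)\|_2.
\]
For fixed $\varphi$ and $x$, abbreviate
\[
u_t=P_{\tau-t}\varphi,\qquad w_i=\sup_z\e^{-\eta|z-i/R|}\bar G_\varphi(z,x).
\]
Note that $w_i\le\e^{\eta|i-k|/R}w_k$.

\begin{lemma}\label{crude}
For $t\le\tau$, all sites $i,k$ and $a\in S$, and for $Z=X_t$ or $Z=X_t^{i,a}$, we have
\[
\|\nabla_ku_t(Z)\|_2\le C_\tau w_k.
\]
\end{lemma}

\begin{proof}
Run $Z^{k,b}$ and $Z^{k,b'}$ from time $t$ to time $\tau$ with the clocks of $X$, and call the results $\xi,\xi'$. Pass from $\xi$ to $\xi'$ one site at a time. Let $Y_z$ be the intermediate configuration that maximises $G_\varphi(z,\cdot)$. It differs from $X_\tau$ only where $\xi$ or $\xi'$ does. By the choice of $C_0$ and the Cauchy--Schwarz inequality, it is admissible. Moreover,
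\[
|\varphi(\xi)-\varphi(\xi')|\le C\,\Xi\sum_z\e^{-2|z-k/R|}G_\varphi(z,Y_z).
\]
Take the conditional expectation given the past at time $t$, and use Cauchy--Schwarz with \eqref{Xi}. Taking the $L^2$ norm then gives the bound $C_\tau\sum_z\e^{-2|z-k/R|}\bar G_\varphi(z,x)\le C_\tau w_k$.
\end{proof}

\begin{proposition}\label{onestep}
For every $\gamma_0>0$ there are $\tau>0$, $\gamma_1\ge\gamma_0$ and a neighbourhood $\mathscr N$ of $p_*$ such that, for large $R$ and all $\varphi\in\mathscr D$, $x$ and $z$,
\[
G_{P_\tau\varphi}(z,x)\le\gamma\,\sup_{z'}\e^{-\eta|z-z'|}\bar G_\varphi(z',x),\qquad
\gamma=\begin{cases}\gamma_0,&\theta_z\hat x\in\mathscr N,\\ \gamma_1,&\text{otherwise.}\end{cases}
\]
\end{proposition}

\begin{proof}
Lemma \ref{crude} at $t=0$ provides $\gamma_1$ for any $\tau$. By translation invariance, take $z=0$. It suffices to show that along any sequence with $R\to\infty$, $\hat x\to p_*$ and $j/R\to r_0\in[0,1]^d$,
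\begin{equation}\label{goal}
\nabla_jP_\tau\varphi(x)\le\big(C(1+\tau)\e^{-\lambda\tau}+o(1)\big)w_j,
\end{equation}
where $o(1)$ does not depend on $\varphi$. One then chooses $\tau$ large. By Lemma \ref{lln}, along such a sequence $\hat X_t\to p_*$ in probability, uniformly on $[0,\tau]$. Together with \eqref{JR}, this shows that
\[
\delta_i:=\sup_{t\le\tau}\max_{|k-i|\le R}\|h_k(X_t)-p_*\|_2\longrightarrow0,
\]
uniformly for $i/R$ in bounded sets.

\smallskip
{\it Step 1: an equation for the gradient.} Let $U^i_t(y)$ be the column vector $(u_t(y^{i,a}))_{a\in S}$ minus its mean. Its norm is comparable to $\nabla_iu_t(y)$. We have $(\partial_t+L)u_t=0$, and $h_i(y)$ does not depend on $y_i$. Hence, up to a term independent of $a$,
\begin{equation}\label{exact}
\begin{split}
\big((\partial_t+L)U^i_t(y)\big)_a={}&-\big(Q(h_i(y))U^i_t(y)\big)_a\\
&-\sum_{k\ne i}\sum_b\big[c_{y_kb}(h_k(y^{i,a}))-c_{y_kb}(h_k(y))\big]D_{kb}u_t(y^{i,a}).
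\end{split}
\end{equation}
Here $h_k(y^{i,a})-h_k(y)=J^R_{k-i}(e_a-e_{y_i})$. So Lemma \ref{crude} bounds the $L^2$ norms of both $U^i_t(X_t)$ and $(\partial_t+L)U^i_t(X_t)$ by $C_\tau w_i$. Dynkin's formula for the squares of the components of $U^i$ now gives
\begin{equation}\label{energy}
\E\int_0^\tau\Gamma^i_t(X_t)\,\d t\le C_\tau w_i^2,\qquad
\Gamma^i_t(y):=\sum_{k,b}c_{y_kb}(h_k(y))\,|D_{kb}U^i_t(y)|^2.
\end{equation}

\smallskip
{\it Step 2: linearisation.} For $b\ne y_k$, the square bracket in \eqref{exact} equals
\[
J^R_{k-i}\big[B(e_{y_k})_{ab}-B(e_{y_k})_{y_ib}\big]+O\big(J^R_{k-i}(|h_k(y)-p_*|+R^{-d})\big).
\]
In the contribution of the leading term, replace $D_{kb}u_t(y^{i,a})$ by $D_{kb}u_t(y)$. These differ by at most $2|D_{kb}U^i_t(y)|$. If $c_{y_kb}(p_*)=0$, then $p_*$ is an interior minimum of this rate, and the leading term vanishes. Otherwise we have
\[
1\le C\Big(\sqrt{c_{y_kb}(h_k(y))}+|h_k(y)-p_*|\Big).
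\]
After the replacement, the term containing $B(e_{y_k})_{y_ib}$ does not depend on $a$. Also, $|D_{kb}U^i_t(y)|\le C\max_a\nabla_ku_t(y^{i,a})$ and $\sum_k(J^R_{k-i})^2\le CR^{-d}$. Therefore, modulo constant vectors,
\begin{equation}\label{back}
(\partial_t+L)U^i_t=-Q_*U^i_t-\sum_kJ^R_{k-i}B(e_{y_k})U^k_t+\mathcal R^i_t,
\end{equation}
where, by Cauchy--Schwarz,
\[
|\mathcal R^i_t|\le C|h_i-p_*|\nabla_iu_t+C\sum_kJ^R_{k-i}\big(|h_k-p_*|+R^{-d}\big)\max_a\nabla_ku_t(y^{i,a})+CR^{-d/2}\sqrt{\Gamma^i_t}.
\]
Lemma \ref{crude} and \eqref{energy} yield
\begin{equation}\label{rem}
\E\int_0^\tau|\mathcal R^i_t(X_t)|\,\d t\le C_\tau w_i\big(\delta_i+R^{-d/2}\big).
\end{equation}

\smallskip
{\it Step 3: the adjoint equation.} Fix $a,b\in S$. Define adapted row vectors of sum zero by
\begin{equation}\label{adj}
\frac{\d}{\d t}\mu^k_t=\mu^k_tQ_*+\sigma^k_tB(e_{X_t(k)}),\qquad\sigma^k_t=\sum_iJ^R_{k-i}\mu^i_t,\qquad\mu^k_0=\1_{\{k=j\}}(e_a-e_b).
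\end{equation}
Picard iteration gives deterministic numbers $m_k$ such that $|\mu^k_t|\le m_k$ on $[0,\tau]$ and $\sum_k\e^{|k|/R}m_k\le C_\tau$. Apply the product rule to $\sum_k\mu^k_tU^k_t(X_t)$. The linear terms of \eqref{back} and \eqref{adj} cancel, so
\begin{equation}\label{dual}
P_\tau\varphi(x^{j,a})-P_\tau\varphi(x^{j,b})=\E\sum_k\mu^k_\tau U^k_\tau(X_\tau)-\E\int_0^\tau\sum_i\mu^i_t\mathcal R^i_t(X_t)\,\d t.
\end{equation}
By \eqref{rem}, the last term is bounded by
\[
C_\tau w_j\sum_im_i\e^{\eta|i|/R}(\delta_i+R^{-d/2})=o(1)\,w_j.
\]
Put $\Theta=\sum_k\e^{2\eta|k|/R}|\mu^k_\tau|$, so that $\Theta\le C_\tau$. The first term on the right of \eqref{dual} is bounded by
\begin{equation}\label{first}
C\|\Theta\|_2\sum_z\e^{-2\eta|z|}\bar G_\varphi(z,x)\le C\|\Theta\|_2\,w_j.
\end{equation}

\smallskip
{\it Step 4: averaging.} The function $\hat\sigma_t(r)=R^d\sigma_t^{\lfloor Rr\rfloor}$ solves
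\[
\partial_t\hat\sigma=\hat\sigma Q_*+\mathcal J_R\big(\hat\sigma B(\hat X_t)\big).
\]
Let $\bar\sigma$ solve \eqref{sigbar}. Then $f=\hat\sigma-\bar\sigma$ satisfies $\|f_0\|_\eta\to0$ and
\[
\partial_tf=fQ_*+\mathcal J_R\big(fB(\hat X_t)\big)+(\mathcal J_R-J*{})\big(\bar\sigma B(\hat X_t)\big)+J*\big(\bar\sigma B(\hat X_t-p_*)\big).
\]
The third term tends to zero in $\|\cdot\|_\eta$ by \eqref{JR}. The fourth tends to zero in probability at each $(t,r)$, by weak-$*$ convergence, and it is dominated by $CJ*|\bar\sigma_t|$. Dominated convergence and Gronwall's inequality give $\E\sup_{t\le\tau}\|f_t\|_\eta\to0$. Variation of constants in \eqref{adj} and Lemma \ref{lin} now give
\[
\Theta\le C\e^{-\lambda\tau}+C\int_0^\tau\e^{-\lambda(\tau-t)}\|\hat\sigma_t\|_\eta\,\d t\le C(1+\tau)\e^{-\lambda\tau}+o(1)
\]
in probability. Since $\Theta\le C_\tau$, the same bound holds in $L^2$. With \eqref{dual} and \eqref{first}, this proves \eqref{goal}.
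\end{proof}

\subsection{Regions far from equilibrium}\label{secbar}
Set $\kappa=\sum_{z\in\Z^d}\e^{-\eta|z|/2}$ and $\gamma_0=1/(4\kappa)$. Fix $\tau,\gamma_1,\mathscr N$ from Proposition \ref{onestep}. \emph{Step $k$} will mean time $k\tau$.

We first construct a trapping region. By $({\bf A}_2)$, the function
\[
W(p)=\sup_{n\ge0}(2-2^{-n})\dist(\Phi_{n\tau}p,p_*)
\]
is continuous on $\mathscr N_0$. It satisfies $W(\Phi_\tau p)<W(p)$ for $p\in\mathscr N_0\setminus\{p_*\}$, because the suprema are attained. Also $W\ge\dist(\cdot,p_*)$. So for small $c>0$, the set $\mathscr U=\{W<c\}$ is open, the set $\mathscr K=\{W\le c\}$ is compact and contained in $\mathscr N\cap\mathscr N_0$, and $\Phi_\tau\mathscr K\subset\mathscr U$. By compactness and continuity of translations, there are $\delta>0$ and $\ell\in\mathbb N$ such that
\begin{equation}\label{trap}
p\in\mathscr U,\quad|r|\le2/\ell,\quad\dist(q,\theta_r\Phi_\tau p)\le2\delta\quad\Longrightarrow\quad q\in\mathscr U.
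\end{equation}
Fix $D$ such that profiles agreeing on $[-D,D]^d$ are at distance at most $\delta$.

Let $\LL=\ell^{-1}\Z^d$. Call $r\in\LL$ \emph{good} for $x$ if $\theta_r\hat x\in\mathscr U$, and let $g(x)$ be the set of good points. For $A\subset\LL$, let $A^+$ be its closed $2/\ell$-neighbourhood in $\LL$. Apply Lemma \ref{lln} with $\tau,\delta,C_0,\ell$, put $\varepsilon=\e^{-cR^d}$, and call the points of $\mathcal E$ \emph{errors}. By \eqref{trap}, every admissible $Y$ satisfies
\begin{equation}\label{spread}
g(Y)\supset g(x)^+\setminus\mathcal E,\qquad\P(E\subset\mathcal E)\le\varepsilon^{|E|}.
\end{equation}

A \emph{history} consists of sets $A_k\subset\LL$, $k\ge0$, and an error set $\mathcal E\subset\LL\times\mathbb N$, such that $r\in A_{k-1}^+$ and $(r,k)\notin\mathcal E$ imply $r\in A_k$. A set of space-time points is \emph{flat} if, at each time, its points lie on one line parallel to the first coordinate axis.

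A \emph{forward barrier of length $m$ at $(r,k)$} is a flat sequence of $m$ points with the following properties. It starts at $(r,k)$, its increments are at most $4/\ell$ in space and $2$ in time, and it visits at least $m/8$ distinct errors at times greater than $k$. For a \emph{backward barrier}, we count errors at times at most $k$ instead. Put $\rho=10\cdot9^d(2\varepsilon)^{1/8}$, and take $R$ so large that $\rho\le1/4$.

\begin{lemma}\label{bar}
\begin{enumerate}
\item[(a)] Suppose that $r\in A_k$, $r'\notin A_{k'}$ and $|r-r'|\le(k'-k)/\ell$. Then there is a forward barrier at $(r,k)$ or a backward barrier at $(r',k')$.
\item[(b)] Suppose that $\P(E\subset\mathcal E)\le C_1(2\varepsilon)^{|E|}$ for all finite flat $E$. Then a given point has a forward barrier of length $m$ with probability at most $C_1\rho^m$. Given $n$ points at distinct times, all of them have forward barriers with probability at most $C_1(2\rho)^{n/2}$. The same bounds hold for backward barriers.
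\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $N=k'-k$. Choose $r=r_0,\dots,r_N=r'$ in $\LL$ with increments at most $1/\ell$. With $\iota$ the first unit vector of $\R^d$, embed the lattice rectangle $[0,\lceil N/2\rceil]\times[0,\lfloor N/2\rfloor]$ by
\[
(s_1,s_2)\mapsto\big(r_s+(s_1-\lceil s/2\rceil)\iota/\ell,\;k+s\big),\qquad s=s_1+s_2.
\]
This map is injective and has flat image. It sends the lower left corner to $(r,k)$ and the upper right corner to $(r',k')$. A step north or east has spatial length at most $2/\ell$.

Let $\mathcal C$ be the set of points reached from $(0,0)$ by north and east steps that never land on an error. It does not contain the upper right corner. Replace lattice points by unit squares, and follow the outer boundary of $\mathcal C$ clockwise from the lower left corner of the rectangle. Stop at the first return to the bottom or right side, and keep the part after the last visit to the left or top side. This arc has $m_0\ge1$ edges, none on the boundary of the rectangle.

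The function $s_1-s_2$ is at most $0$ at the start of the arc and at least $1$ at its end. So at least half of the edges go east or south. The square to the left of such an edge is an error, and each square is counted at most twice. Hence the $m_0$ squares to the left of the arc include at least $m_0/4$ distinct errors.

Moreover, $|s_1-s_2|\le m_0$ at the start of the arc. So at most $m_0$ further squares, along the left or top side, join the sequence to the lower left or the upper right corner. Consecutive squares touch, and the image of the extended sequence is the required barrier.

(b) There are at most $(5\cdot9^d)^m$ sequences of length $m$ from a given point, and each has at most $2^m$ subsets. This gives the first bound.

For the second, take a barrier at the earliest point, say at time $k_1$ and of length $m_1$. Then take a barrier at the earliest point with time at least $k_1+2m_1$, and continue. The errors counted in these barriers lie in disjoint time intervals, so their union is flat. The lengths determine the selected points, and their sum $m$ is at least $n/2$. As $m$ has $2^{m-1}$ compositions, the probability is at most $C_1\sum_{m\ge n/2}2^{m-1}\rho^m\le C_1(2\rho)^{n/2}$. For backward barriers, start from the latest point.
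\end{proof}

For a copy $X$ of the process, let $\Omega_n(X)$ be the event that the origin is good at more than $3n/4$ of the steps $0,\dots,n-1$. From now on, constants $C_\varphi$ may depend on $\varphi$ and $R$.

\begin{proposition}\label{forget}
There is $M\in\mathbb N$ such that the following holds for large $R$. Let $X,X'$ be independent copies with arbitrary initial laws, let $\varphi$ be local, and let $N=(M+1)n$. Then
\[
\E\Big[\1_{\Omega_n(X)\cap\Omega_n(X')}\big|P_{n\tau}\varphi(X_{N\tau})-P_{n\tau}\varphi(X'_{N\tau})\big|\Big]\le C_\varphi2^{-n}.
\]
\end{proposition}

\begin{proof}
{\it Step 1: iteration.} Let $\gamma(z,A)=\gamma_0$ if $z\in A$, and $\gamma(z,A)=\gamma_1$ otherwise. For a path ${\bf z}=(z_0,\dots,z_n)$ in $\Z^d$, set $|{\bf z}|=\sum_k|z_{k+1}-z_k|$. Define $V_{(z_n)}=1$ and
\[
V_{(z_0,\dots,z_n)}(A)=\gamma(z_0,A)\,\sup_{\mathcal F}\big\|V_{(z_1,\dots,z_n)}(A^+\setminus\mathcal F)\big\|_2.
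\]
The supremum is over random sets $\mathcal F\subset\LL$ with $\P(E\subset\mathcal F)\le\varepsilon^{|E|}$ for all finite $E$.

By induction, $V_{\bf z}(A)$ is decreasing in $A$ and depends only on the part of $A$ in a finite set. So each supremum is attained by a law chosen as a function of that finite part. Consequently,
\begin{equation}\label{V}
V_{\bf z}(A)^2=\E\prod_{k=0}^{n-1}\gamma(z_k,\tilde A_k)^2
\end{equation}
for a chain $\tilde A_0=A$, $\tilde A_k=\tilde A_{k-1}^+\setminus\mathcal F_k$, in which each $\mathcal F_k$ obeys the above bound conditionally on the past.

Let $Z_\varphi$ be the finite set of $z$ with $G_\varphi(z,\cdot)\not\equiv0$. Proposition \ref{onestep}, \eqref{spread} and Minkowski's inequality give, by induction on $n$,
\begin{equation}\label{paths}
G_{P_{n\tau}\varphi}(z_0,x)\le2\|\varphi\|_\infty\sum_{z_1,\dots,z_{n-1}}\ \sum_{z_n\in Z_\varphi}\e^{-\eta|{\bf z}|}\,V_{\bf z}(g(x)).
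\end{equation}

\smallskip
{\it Step 2: interpolation.} Let $\xi^j$ equal $X_{N\tau}$ at the sites lexicographically before $j$, and $X'_{N\tau}$ elsewhere. By telescoping and continuity,
\begin{equation}\label{tel}
\big|P_{n\tau}\varphi(X_{N\tau})-P_{n\tau}\varphi(X'_{N\tau})\big|\le\sum_j\nabla_jP_{n\tau}\varphi(\xi^j).
\end{equation}
Fix $j$ and $\bf z$. Put $A_k=g(X_{k\tau})\cap g(X'_{k\tau})$ for $k<N$, put $A_N=g(\xi^j)$, and continue with the chain in \eqref{V}. As errors, take those of $X$ and $X'$ up to step $N$, and the sets $\mathcal F_k$ afterwards. At step $N$, add the slab $\{r:|r_1-j_1/R|\le D+1\}$.

Around a point outside the slab, the profile of $\xi^j$ agrees with that of $X_{N\tau}$ or $X'_{N\tau}$ up to distance $D$. So \eqref{trap} shows that we have defined a history. A flat set contains a bounded number of points of the slab. By the Markov property and independence, Lemma \ref{bar}(b) therefore applies, with $C_1$ depending on $R$ but not on $n,j,\bf z$.

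\smallskip
{\it Step 3: summation.} Write $\Omega=\Omega_n(X)\cap\Omega_n(X')$. On $\Omega$, we have $0\in A_k$ for more than $n/2$ values of $k<n$. Outside an event of probability at most $2^nC_1(2\rho)^{n/4}$, one of these points $(0,k)$ has no forward barrier.

Suppose that $\bf z$ stays in $\{|z|\le Mn/\ell\}$. By Lemma \ref{bar}(a), every point $(z_k,N+k)$ with $z_k\notin A_{N+k}$ then has a backward barrier. Summing over the set $I$ of such indices $k$, we get
\begin{align*}
\E\big[\1_\Omega V_{\bf z}(g(\xi^j))^2\big]&\le C_1\gamma_1^{2n}2^n(2\rho)^{n/4}+C_1\sum_{I}\gamma_0^{2(n-|I|)}\gamma_1^{2|I|}(2\rho)^{|I|/2}\\
&=C_1\big(2\gamma_1^2(2\rho)^{1/4}\big)^n+C_1\big(\gamma_0^2+\gamma_1^2\sqrt{2\rho}\big)^n\le2C_1(2\gamma_0)^{2n}
\end{align*}
for large $R$. Every other path ending in $Z_\varphi$ has $|{\bf z}|\ge Mn/\ell-C_\varphi$, and $V_{\bf z}\le\gamma_1^n$. Each $z_0$ corresponds to $R^d$ sites $j$. Hence \eqref{paths} and \eqref{tel} bound the expectation in the statement by
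\[
C_\varphi(2\gamma_0\kappa)^n+C_\varphi\big(\gamma_1\kappa\,\e^{-\eta M/(2\ell)}\big)^n.
\]
Since $2\gamma_0\kappa=1/2$, it remains to choose $M$ large.
\end{proof}

\subsection{Convergence to the stationary distribution}
\begin{proof}[Proof of Theorem \ref{main}]
Consider the history $A_k=g(X_{k\tau})$ of one copy, with its own errors. Lemma \ref{bar}(b) holds with $C_1=1$. Call $(r,k)$ a \emph{seed} if $r\in A_k$ and there is no forward barrier at $(r,k)$. Let $\mathcal G$ be the event that a seed exists. Given the past at step $k$, a good point is a seed with probability at least $1-2\rho$.

Choose an open set $\mathscr V\ni p_*$ such that $\dist(\Phi_sp,p_*)\le\delta$ for $p\in\mathscr V$ and $s\le\tau$. Suppose that $\theta_z\hat X_t\in\mathscr V$. By Lemma \ref{lln} and \eqref{trap}, $z$ is good at the next step with conditional probability at least $1-\varepsilon$. Hence
\begin{equation}\label{seed}
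\P(\mathcal G\,|\,\mathscr F_t)\ge1-\varepsilon-2\rho\quad\text{on }\{\theta_z\hat X_t\in\mathscr V\text{ for some }z\in\Z^d\},
\end{equation}
where $(\mathscr F_t)$ is the underlying filtration. By right continuity, the times in the definition of $\mathcal S$ may be taken rational. L\'evy's zero-one law then gives $\mathcal S\subset\mathcal G$ almost surely.

\smallskip
{\it Step 1: the limit along the steps.} For local $\varphi$ and $k\ge(M+2)n$, put
\[
\Omega_{k,n}=\Omega_n\big(X_{(k-(M+2)n)\tau+\cdot}\big),\qquad\psi_{k,n}=P_{n\tau}\varphi(X_{(k-n)\tau}).
\]
Let $F$ be the event that a given point $(r,k_0)$ is a seed. On $F$, if the origin is not good at a step $k'\ge k_0+\ell|r|$, then it has a backward barrier there. So Lemma \ref{bar} gives, for large $R$,
\begin{equation}\label{window}
\P(F\setminus\Omega_{k,n})\le2^n(2\rho)^{n/8}\le2^{-n}\qquad\text{if }k-(M+2)n\ge k_0+\ell|r|.
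\end{equation}
Also, $\psi_{k,n}=\E[\varphi(X_{k\tau})|\mathscr F_{(k-n)\tau}]$. By martingale convergence, for every event $A\in\mathscr F_\infty$ and fixed $n$,
\begin{equation}\label{mart}
\E\big[\1_A(\varphi(X_{k\tau})-\psi_{k,n})\big]\longrightarrow0,\qquad k\to\infty.
\end{equation}

Choose configurations $x_*=x_*(R)$ with $\hat x_*\to p_*$ as $R\to\infty$. Let $X'$ start from $x_*$, and let $F'$ be the event that $(0,0)$ is a seed for $X'$. For large $R$ we have $\P(F')\ge1/2$. Define
\[
b_n=\E\big[P_{n\tau}\varphi(X'_{(M+1)n\tau})\,\big|\,F'\big].
\]
Apply Proposition \ref{forget} to a time shift of $X$ and to $X'$. Replace $\Omega_n(X')$ by $F'$ using \eqref{window}, and average over $X'$. This gives, for every initial law of $X$,
\begin{equation}\label{bn}
\E\big[\1_{\Omega_{k,n}}|\psi_{k,n}-b_n|\big]\le C_\varphi2^{-n}.
\end{equation}
Taking $X$ distributed as $X'$ in \eqref{window}--\eqref{bn}, we find
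\[
\limsup_{k\to\infty}\big|\E[\varphi(X'_{k\tau})\,|\,F']-b_n\big|\le C_\varphi2^{-n}\qquad\text{for every }n.
\]
Thus these conditional expectations converge for every local $\varphi$. Their limits define a probability measure $\pi_R$, and $|b_n-\pi_R(\varphi)|\le C_\varphi2^{-n}$. Hence
\begin{equation}\label{key}
\E\big[\1_{\Omega_{k,n}}|\psi_{k,n}-\pi_R(\varphi)|\big]\le C_\varphi2^{-n}.
\end{equation}
Combine \eqref{window}, \eqref{mart} and \eqref{key}, letting first $k\to\infty$ and then $n\to\infty$. For $A\subset F$, we obtain
\begin{equation}\label{stable}
\E\big[\1_A\varphi(X_{k\tau})\big]\longrightarrow\pi_R(\varphi)\P(A).
\end{equation}
As $\mathcal G$ is a countable union of such events $F$, this holds for all $A\subset\mathcal G$. By density it holds for all continuous $\varphi$.

\smallskip
{\it Step 2: invariance and proof of {\rm(i)}.} The family $\{P_s\varphi:s\le\tau\}$ is compact in the uniform norm. So \eqref{stable} and the argument for \eqref{mart} give, uniformly in $s\in[0,\tau]$,
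\begin{equation}\label{off}
\E\big[\1_A\varphi(X_{k\tau+s})\big]\longrightarrow\pi_R(P_s\varphi)\P(A),\qquad A\subset\mathcal G.
\end{equation}
Start $X$ from $x_*$. The process $X_{s+\cdot}$ is again a copy of the system; let $\mathcal G^s$ be the event that it has a seed. Both $\mathcal G$ and $\mathcal G^s$ have probability at least $1-\varepsilon-2\rho>1/2$. On $A=\mathcal G\cap\mathcal G^s$, compare \eqref{off} with \eqref{stable} for $X_{s+\cdot}$. This gives $\pi_RP_s=\pi_R$.

For large $R$, the origin is also good for the translates of $x_*$ by one lattice unit. The same comparison, made with the translated process, shows that $\pi_R$ is translation invariant. Now (i) follows from \eqref{off} and $\mathcal S\subset\mathcal G$.

\smallskip
{\it Step 3: proofs of {\rm(iii)} and {\rm(ii)}.} Given $F'$, the origin is good at any fixed step with probability at least $1-4\rho$. Since $\mathscr K$ is closed, $\pi_R(\hat x\in\mathscr K)\ge1-4\rho$. Use stationarity, Lemma \ref{lln} with a large fixed $T$, and the uniform attraction of $\mathscr K$. They show that $\hat x\to p_*$ in $\pi_R$-probability as $R\to\infty$.

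Hence $h_i\to p_*$ in probability for each $i$. Passing to the limit in $\pi_R(Lf)=0$ for local $f$, we see that every limit point of $\pi_R$ is stationary for independent chains with generator $Q_*$. By Lemma \ref{lin}, the only such measure is the product of copies of $p_*$. This proves (iii).

For large $R$ we also have $\pi_R(\hat x\in\mathscr V)>0$. Take a continuous $\varphi\ge0$ that vanishes off $\{\hat x\in\mathscr V\}$ and has $\pi_R(\varphi)>0$. On $\mathcal G\setminus\mathcal S$, we have $\varphi(X_t)=0$ for large $t$. By \eqref{stable}, this event is null. So (ii) follows from \eqref{seed}.
\end{proof}

\section{Proofs of Theorems \ref{erg} and \ref{cc}}\label{sec3}

\subsection{Proof of Theorem \ref{erg}}
For large $R$, the origin is good for every configuration that agrees with $x_*$ on a suitable finite box. Since the rates are positive, the origin is therefore good at each step with conditional probability at least some $a_R>0$.

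Wait for a step $k$ at which it is good. With conditional probability at least $1/2$, the point $(0,k)$ is a seed. Otherwise it has a shortest forward barrier, of length $m$ say. This is known at step $k+2m$, and it has conditional probability at most $\rho^m$. In that case, begin again at step $k+2m$.

The number of trials has a geometric tail, and the length of each unsuccessful trial has an exponential tail. Hence the probability that none of $(0,0),\dots,(0,n)$ is a seed is at most $C\e^{-cn}$, uniformly in $x$, with constants depending on $R$.

Take $n=\lfloor k/(M+3)\rfloor$. Summing \eqref{window} over these $n+1$ possible seeds gives $\P(\Omega_{k,n}^c)\le C\e^{-cn}+(n+1)2^{-n}$. By \eqref{key},
\[
\big|P_{k\tau}\varphi(x)-\pi_R(\varphi)\big|\le C_\varphi2^{-n}+2\|\varphi\|_\infty\P(\Omega_{k,n}^c).
\]
This decays exponentially in $k$, uniformly in $x$. Since $\|P_t\varphi-\pi_R(\varphi)\|_\infty$ is non-increasing in $t$, the theorem follows. \qed

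\subsection{Proof of Theorem \ref{cc}}
In this subsection we write $p=(u,v,w)$. Equation \eqref{mf} becomes
\begin{equation}\label{sirsmf}
\partial_tu=\alpha w-\beta u\,J*v,\qquad\partial_tv=\beta u\,J*v-v,\qquad\partial_tw=v-\alpha w.
\end{equation}
Its interior equilibrium is
\[
u_*=\frac1\beta,\qquad v_*=\frac{\alpha(1-u_*)}{1+\alpha},\qquad w_*=\frac{v_*}\alpha.
\]
As $J$ is even, $\Sigma\subset[-1,1]$. In the coordinates $(v,w)$, the map in $({\bf A}_3)$ has the matrix
\[
\begin{pmatrix}\zeta-1-\beta v_*&-\beta v_*\\1&-\alpha\end{pmatrix}.
\]
Its trace is negative and its determinant is positive, so $({\bf A}_3)$ holds. The next two lemmas will give $({\bf A}_2)$ with
\[
\mathscr N_0=\Big\{p:\int_{[0,1]^d}v>v_*/2\Big\}.
\]
The passage from persistence to entire solutions follows a standard scheme for spreading problems; compare \cite{DGM}.

\begin{lemma}\label{pers}
There is $c_0>0$ with the following property. For every bounded set in $\R^d$, there is a time after which all solutions started in $\mathscr N_0$ satisfy $u,v,w\ge c_0$ almost everywhere on that set.
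\end{lemma}

\begin{proof}
At each point $r$, $p_t(r)$ is the law of a cyclic chain with rates $\beta J*v_t(r)\le\beta$, $1$ and $\alpha$. Hence $u_t\ge c_1>0$ for $t\ge1$. We always have $v_t\ge\e^{-(t-s)}v_s$ for $t\ge s$, and for $t\ge1$ we have $\partial_tv\ge\beta c_1J*v-v$. On any given cube, a sufficiently high convolution power of $J$ is bounded away from zero. So for all $h,K>0$,
\begin{equation}\label{harn}
v_{t+h}(r)\ge c(h,K)\int_{|r'-r|\le K}v_t(r')\,\d r',\qquad t\ge1.
\end{equation}

Fix $\epsilon\in(0,1)$ with $g:=\beta(1-\epsilon)^2-1>0$, and set $h=\epsilon/(3\beta)$. Convolution with $J$, restricted to a cube $\Lambda$, is compact, self-adjoint and positivity preserving on $L^2(\Lambda)$. Testing with $\1_\Lambda$ shows that its top eigenvalue exceeds $1-\epsilon$ for large $\Lambda$. We obtain a bounded function $\psi\ge0$, supported in $\Lambda$, with $\int\psi=1$ and $J*\psi\ge(1-\epsilon)\psi$. Put $m(t)=\int\psi v_t$.

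Choose $T\ge1$ such that the sum of independent exponential variables of rates $1$ and $\alpha$ exceeds $T$ with probability at most $\epsilon/3$. For $t\ge T+1$ and $s\in[t-T,t-h]$, \eqref{harn} gives
\[
m(t)\ge\e^{-T}m(s+h)\ge c_2\sup_\Lambda J*v_s.
\]
Suppose that $m(t)\le m_0:=c_2\epsilon/(3\beta T)$. On $\Lambda$, the infection rate integrated over $[t-T,t]$ is then at most $\epsilon/3+\beta h=2\epsilon/3$. By the choice of $T$, we get $u_t\ge1-\epsilon$ on $\Lambda$. Since $J$ is even, this implies $m'(t)\ge g\,m(t)$. Therefore
\[
m(t)\ge\min\big\{m_0,\;m(T+1)\,\e^{g(t-T-1)}\big\},\qquad t\ge T+1.
\]

The same holds for each translate of $\psi$, with the same $m_0$. By \eqref{harn}, $m(T+1)$ is bounded below, uniformly over $\mathscr N_0$ and over translates in a bounded set. So $m\ge m_0$ after a time uniform over these data. Another application of \eqref{harn} bounds $v$ below by a constant independent of the bounded set. The last equation in \eqref{sirsmf} then does the same for $w$.
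\end{proof}

The functional below is of the Volterra type used for multigroup SIR equations in \cite{GLS}. The weight $v_*w_*$ on the immune class is what makes it work for all parameters of \eqref{sirsmf}.

\begin{lemma}\label{entire}
Every solution of \eqref{sirsmf} on $\R\times\R^d$ with values in $\Delta$ and with $u,v,w\ge c_0>0$ equals $p_*$.
\end{lemma}

\begin{proof}
Let $H(s)=s-1-\log s$, and put
\[
x=\frac u{u_*},\quad y=\frac v{v_*},\quad z=\frac w{w_*},\quad Y=J*y,\qquad V=u_*H(x)+v_*H(y)+v_*w_*H(z).
\]
The right-hand sides of \eqref{sirsmf} are $v_*(z-xY)$, $v_*(xY-y)$ and $v_*(y-z)$. The relation $u+v+w=1$ gives $v_*(y-z)=1-u_*x-(1-u_*)z$. Hence
\[
\frac{\partial_tV}{v_*}=z-\frac zx+Y-y+1-\frac{xY}y+\Big(1-\frac1z\Big)\big(1-u_*x-(1-u_*)z\big).
\]
By $1-s\le-\log s$ and Jensen's inequality,
\[
1-\frac{xY}y\le-\log x+\log y-J*\log y.
\]
It follows that
\begin{equation}\label{lyap}
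\frac{\partial_tV}{v_*}\le F(u_*)+J*H(y)-H(y),
\end{equation}
where $F$ is the affine function
\[
F(s)=z-\frac zx-\log x+\Big(1-\frac1z\Big)\big(1-sx-(1-s)z\big).
\]

We evaluate $F$ at $0$ and at $\bar s=\min\{1,1/x\}$. First,
\[
F(0)=-H(z/x)-H(1/z).
\]
If $x\ge1$, then $F(\bar s)=-H(1/x)\le0$. If $x<1$, we use $z/x+1/z\ge2/\sqrt x$ and $-\log x\le(1-x)/\sqrt x$ to get
\[
F(\bar s)=(1-x)\Big(1-\frac zx-\frac1z\Big)-\log x\le(1-x)\Big(1-\frac1{\sqrt x}\Big)\le0.
\]
Now $1-u_*/\bar s=\min\{1-u_*,1-u\}$ is bounded away from zero, and $F(u_*)\le(1-u_*/\bar s)F(0)$. The variables $x,y,z$ stay in a compact subset of $(0,\infty)$, and $y-1$ is a linear combination of $x-1$ and $z-1$. Therefore $v_*F(u_*)\le-cV$ for some $c>0$.

Let $\chi(r)=\e^{-a|r|}$, so that $J*\chi\le\e^a\chi$. Integrate \eqref{lyap} against $\chi$, and use $v_*H(y)\le V$. This gives
\[
\frac{\d}{\d t}\int\chi V\le(-c+\e^a-1)\int\chi V.
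\]
For small $a>0$ the coefficient is negative. Since $\int\chi V$ is non-negative and bounded for $t\in\R$, it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cc}]
Let $p^n\in\mathscr N_0$ and $t_n\to\infty$. By compactness and continuity of the flow, a subsequence of $(\Phi_{t_n+t}p^n)$ converges, for every $t\in\R$, to an entire solution. By Lemmas \ref{pers} and \ref{entire}, this solution is $p_*$. Thus $({\bf A}_2)$ holds, and Theorem \ref{main} applies. Part (iii) gives $\pi_R\ne\delta_{\bf0}$ for large $R$.

For large $R$, there is a finite box $\Lambda\supset[0,R)^d\cap\Z^d$ such that $\hat y\in\mathscr V$ whenever $y$ agrees with $x_*$ on $\Lambda$. Suppose that site $i$ is infected, and let $z=\lfloor i/R\rfloor$. In $Rz+\Lambda$, consider the following sequence of transitions. First, all immune sites become susceptible. Next, the infection spreads from $i$ through nearest neighbours to the whole box. Finally, selected sites recover and lose their immunity, so as to form the translate of $x_*$.

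The rates of these transitions are bounded below at fixed $R$, and all rates are bounded above. So, one time unit later, the profile translated by $z$ lies in $\mathscr V$ with probability at least some $a_R>0$, whatever the rest of the configuration. By the conditional Borel--Cantelli lemma, survival of the infection implies $\mathcal S$ almost surely.

Theorem \ref{main}(i) now gives the limit $\pi_R$ on the event of survival. On its complement, each site is eventually susceptible for ever, and the limit is $\delta_{\bf0}$. This proves the convergence. Since $\pi_R\ne\delta_{\bf0}$, part (i) also shows that $\mathcal S$ implies survival almost surely. So the construction above and part (ii) give $q(x)>0$ whenever $x$ has an infected site. Finally, integrating the convergence against a stationary distribution shows that it is a convex combination of $\pi_R$ and $\delta_{\bf0}$.
\end{proof}

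\end{document}
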